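\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{glh}{Generalized Lindel\"of Hypothesis (GLH)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\N}{\mathrm{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
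\newcommand{\half}{\tfrac12}

\title[Twisted $2k$th moments of Hecke $L$-functions]{Twisted $2k$th moments of Hecke $L$-functions, and the sixth and eighth moments over every number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any number field. We study the $L$-functions of the unitary Hecke characters of $K$ whose conductors have norm about $Q$, averaged with respect to Haar measure. We prove the conjecture of Conrey, Farmer, Keating, Rubinstein, and Snaith for the sixth moment, with all lower order terms and error $O(Q^{7/4+\varepsilon})$, and we prove the conjectured asymptotic formula for the eighth moment. For every $k\ge4$ we establish the predicted zero- and one-swap terms of the twisted $2k$th moment for Dirichlet polynomials of length up to $Q^{k/(k-2)-\varepsilon}$. These results are unconditional. On the Generalized Lindel\"of Hypothesis the length may be as large as $Q^{2-\varepsilon}$. The proofs replace the asymptotic large sieve by an exact reciprocity formula on the ideles.
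\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Historical overview and motivation}

Keating and Snaith \cite{KS} predicted the leading term of every moment of the Riemann zeta-function. Conrey, Farmer, Keating, Rubinstein, and Snaith \cite{CFKRS} then gave a ``recipe'' that predicts the whole main term for the integral moments of a general family of $L$-functions. For $\zeta(s)$ the prediction is known only for the second and fourth moments, and even the order of magnitude of the sixth is open (see \cite{dFP}).

More is possible when the conductor varies. In 1970, Huxley \cite{Hux2} used the large sieve to bound the sixth and eighth moments of Hecke $L$-functions on average over the conductor. Over $\mathbb Q$ his bounds have since become asymptotic formulas. Conrey, Iwaniec, and Soundararajan introduced the asymptotic large sieve \cite{CISALS} and used it to evaluate the sixth moment of Dirichlet $L$-functions, with a short average along the critical line and error $O(Q^{19/10+\varepsilon})$ \cite{CIS6}. Chandee and Li \cite{CL} treated the eighth moment under the Generalized Riemann Hypothesis. Chandee, Li, Matom\"aki, and Radziwi\l\l\ removed that hypothesis \cite{CLMR8}, and they also removed the short average from the sixth moment \cite{CLMR6}. The method has recently been applied to twists of automorphic $L$-functions \cite{CKLT,ChenLin}.

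The recipe writes a moment as a sum of terms in which $\ell$ shifts are ``swapped'' between the $L$-functions and their conjugates. Conrey and Keating \cite{CK} proposed to isolate these terms by truncating the Dirichlet series at a length $X$. For conductors of size $Q$, the $\ell$-swap terms should appear when $X$ passes $Q^\ell$. Baluyot and Turnage-Butterbaugh \cite{BT} found the one-swap terms in the twisted $2k$th moment of Dirichlet $L$-functions for every $k$ and $Q<X<Q^2$, assuming the Generalized Lindel\"of Hypothesis. Rodgers and Soundararajan \cite{RS} had earlier evaluated the related variance of the $k$-fold divisor function, unconditionally for $X\le Q^{(k+2)/k-\varepsilon}$.

All of these asymptotic formulas concern $\mathbb Q$. Over other number fields there is a substantial theory of the fourth moment \cite{Sarnak,Duke,Nelson}, but we know of no asymptotic formula for a sixth or eighth moment in the full family of Hecke characters. The asymptotic large sieve exchanges a divisor of $m\pm n$ with its complementary divisor. In a number field the sign $\pm$ becomes the whole group of units, and the number of characters of a given conductor and infinity type varies irregularly. Moreover, already over $\mathbb Q$, identifying the resulting main terms with those of the recipe takes a long calculation \cite{BT}.

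In this paper we prove all three kinds of result over an arbitrary number field. We write the moment as a sum over $\gamma\in K^\times$ of a product of local functions, and we apply the product formula to $\gamma-1$. This is an adelic form of the divisor switch of Conrey, Iwaniec, and Soundararajan. It gives an exact reciprocity formula in which the units and the class group need no separate treatment. The one-swap terms come from a single local beta integral, which has the same form at every place. Over $\mathbb R$ this is the integral used to separate variables in \cite{BT}. At the finite places it does the work of the divisor function identities of \cite{CK,BT}.

We use two further ideas from earlier work. The analytic continuation of a double Dirichlet series by convexity is in the spirit of Diaconu, Goldfeld, and Hoffstein \cite{DGH}. For the eighth moment we shorten the approximate functional equation and control the difference by shifted moments, as in \cite{SY,CL,CLMR8}.

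\section{Main results}

Let $K$ have degree $n$ and absolute discriminant $D$, and let $\varrho$ be the residue of $\zeta_K(s)$ at $s=1$. Write $\fX$ for the group of unitary characters of $\mathbb A_K^\times/K^\times$, and $\Omega$ for the group of unitary characters of $K_\infty^\times=\prod_{v\mid\infty}K_v^\times$. Their Haar measures $d\chi$ and $d\omega$ are normalized in Section~\ref{sec:notation}. The components of $\fX$ are the lines $\{\chi|\cdot|^{it}:t\in\mathbb R\}$. An integral over $\fX$ is therefore a sum over primitive Gr\"ossencharaktere combined with an integral along the critical line. For $K=\mathbb Q$ this is the kind of average taken in \cite{CIS6,CL,CLMR8}.

Let $q(\chi)$ be the norm of the conductor of $\chi$, and put $\chi(\fn)=0$ if the ideal $\fn$ is not coprime to the conductor. The functional equation is
\begin{equation}\label{FE}
L(s,\chi)=\epsilon(\chi)q(\chi)^{\frac12-s}\sX(s,\chi_\infty)L(1-s,\chi^{-1}),\qquad
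\sX(s,\omega)=D^{\frac12-s}\frac{L_\infty(1-s,\omega^{-1})}{L_\infty(s,\omega)},
\end{equation}
with $\epsilon(\chi)\epsilon(\chi^{-1})=1$.

Fix $W\in C_c^\infty(0,\infty)$. A function $g$ on $\Omega$ is \emph{admissible of width $\vartheta$} if $g(\omega\prod_{v\mid\infty}|\cdot|_v^{\lambda_v})$ extends holomorphically to $|\re\lambda_v|\le\vartheta$ and decays there faster than every power of the archimedean parameters. A Gaussian on one component of $\Omega$ is an example. In this section $g$ is fixed and admissible of width $1$.

For a finite multiset $A\subset\mathbb C$, define $\tau_A$ by $\sum_\fn\tau_A(\fn)\N\fn^{-s}=\prod_{\alpha\in A}\zeta_K(s+\alpha)$. Put $A_s=\{\alpha+s:\alpha\in A\}$ and $A^-=\{-\alpha:\alpha\in A\}$. For nonempty $A,B$ and coprime integral ideals $\fh,\fk$, we study
\begin{equation}\label{Mdef}
M(A,B)=\int_\fX W\Big(\frac{q(\chi)}Q\Big)g(\chi_\infty)\chi(\fh)\overline\chi(\fk)L_{A,B}(\chi)\,d\chi,
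\end{equation}
where
\[
L_{A,B}(\chi)=\prod_{\alpha\in A}L(\half+\alpha,\chi)\prod_{\beta\in B}L(\half+\beta,\chi^{-1}).
\]

To state the prediction, write $p=\N\fp$ and $e_\fp=\ord_\fp\fh-\ord_\fp\fk$ for a prime ideal $\fp$, and set
\[
\Theta_\fp(e;A,B)=\sum_{\substack{i,l\ge0\\ i-l=e}}\frac{\tau_A(\fp^i)\tau_B(\fp^l)}{p^{(i+l)/2}},\qquad
F_\fp(A,B)=\begin{cases}\Theta_\fp(-e_\fp;A,B)&\text{if }\fp\mid\fh\fk,\\[1mm]
\Theta_\fp(0;A,B)+\frac1p-\frac1{p^2}-\frac1{p^3}&\text{if }\fp\nmid\fh\fk.\end{cases}
\]
Let $\cA(A,B)=\varrho\prod_\fp(1-1/p)F_\fp(A,B)$, continued meromorphically in the shifts. The sum of the $\ell$-swap terms is
\begin{equation}\label{Mell}
\begin{split}
\cM_\ell(A,B)=\sum_{\substack{U\subseteq A,\ U'\subseteq B\\|U|=|U'|=\ell}}&Q^{2-\Sigma}\,\widetilde W(2-\Sigma)\,\cA\big(A\smallsetminus U\cup U'^-,\,B\smallsetminus U'\cup U^-\big)\\
&\times\int_\Omega g(\omega)\prod_{\alpha\in U}\sX(\half+\alpha,\omega)\prod_{\beta\in U'}\sX(\half+\beta,\omega^{-1})\,d\omega.
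\end{split}
\end{equation}
Here $\Sigma=\Sigma(U,U')$ is the sum of the elements of $U$ and $U'$, and $\widetilde W$ is the Mellin transform of $W$.

\begin{conjecture}[The recipe]\label{conj}
If $|A|=|B|=k$ and the shifts are $\ll1/\log Q$, then $M(A,B)=\sum_{\ell=0}^k\cM_\ell(A,B)+O_{\fh,\fk}(Q^{2-\eta})$ for some $\eta>0$.
\end{conjecture}

In the following theorems, all shifts are $\ll1/\log Q$ and $Q\to\infty$.

\begin{theorem}\label{thm:six}
If $|A|=|B|=3$, then
\[
M(A,B)=\sum_{\ell=0}^3\cM_\ell(A,B)+O\big(Q^{\frac74+\varepsilon}\N(\fh\fk)^{\frac14+\varepsilon}\big).
\]
\end{theorem}

\begin{theorem}\label{thm:eight}
If $|A|=|B|=4$ and $\fh=\fk=(1)$, then
\[
M(A,B)=\sum_{\ell=0}^4\cM_\ell(A,B)+o\big(Q^2(\log Q)^{16}\big).
\]
\end{theorem}

In particular, for $k=3$ and $k=4$,
\begin{equation}\label{leading}
\int_\fX W\Big(\frac{q(\chi)}Q\Big)g(\chi_\infty)|L(\half,\chi)|^{2k}d\chi
=\Big(\frac{g_ka_k}{(k^2)!}\widetilde W(2)\int_\Omega g\,d\omega+o(1)\Big)Q^2(\log Q)^{k^2},
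\end{equation}
where $g_3=42$, $g_4=24024$, and
\[
a_k=\varrho^{k^2+1}\prod_\fp\Big(1-\frac1p\Big)^{k^2+1}\bigg(\sum_{i\ge0}\binom{i+k-1}{k-1}^2\frac1{p^i}+\frac1p-\frac1{p^2}-\frac1{p^3}\bigg).
\]

Our result for general $k$ needs no integration along the critical line. Let $\fX^0$ and $\Omega^0$ consist of the characters that are trivial on the diagonal copy of $\mathbb R_{>0}$ in $K_\infty^\times$. Then $\fX^0$ is discrete, and for $K=\mathbb Q$ it is the set of primitive Dirichlet characters. Fix a smooth compactly supported function $V$ on $[0,\infty)$, and put
\[
\begin{split}
\mathcal S(\fh,\fk)=\sum_{\chi\in\fX^0}&W\Big(\frac{q(\chi)}Q\Big)g(\chi_\infty)\chi(\fh)\overline\chi(\fk)\\
&\times\sum_\fm\frac{\tau_A(\fm)\chi(\fm)}{\sqrt{\N\fm}}V\Big(\frac{\N\fm}X\Big)\sum_\fn\frac{\tau_B(\fn)\overline\chi(\fn)}{\sqrt{\N\fn}}V\Big(\frac{\N\fn}X\Big).
\end{split}
\]
Let $\cM^0_\ell$ be defined by \eqref{Mell} with $\Omega^0$ in place of $\Omega$, and put
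\[
\mathcal I_\ell(\fh,\fk)=\frac1{(2\pi i)^2}\int_{(1/8)}\int_{(1/8)}X^{s_1+s_2}\widetilde V(s_1)\widetilde V(s_2)\cM_\ell^0(A_{s_1},B_{s_2})\,ds_2\,ds_1.
\]

\begin{theorem}\label{thm:general}
Let $m=\max(|A|,|B|,4)$. For all $X\ge1$,
\[
\mathcal S(\fh,\fk)=\mathcal I_0(\fh,\fk)+\mathcal I_1(\fh,\fk)+O\big(Q^{1+\varepsilon}X^{1-\frac2m+\varepsilon}\max(\N\fh,\N\fk)^{\frac12+\varepsilon}\big).
\]
If the Generalized Lindel\"of Hypothesis holds for $K$, then we may take $m=4$ for all $A$ and $B$.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{itemize}
\item For fixed twists, the error in Theorem~\ref{thm:general} is smaller than $Q^2$ by a power when $X\le Q^{m/(m-2)-\varepsilon}$. This goes beyond the diagonal range $X\le Q$ for every $k$ and every $K$, with no hypothesis.
\item For $K=\mathbb Q$ and $g$ supported on the even characters, $\mathcal S$ is the sum studied in \cite{BT}. Our estimate holds for each pair of twists, and it has no counterpart of the error $Q^{5/2}X^{-1/2}$ that appears there. On the other hand, \cite{BT} gains from averaging over the twists, which we do not attempt.
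\item For $K=\mathbb Q$ the formula \eqref{leading} is due to \cite{CIS6} and \cite{CLMR8}, and the latter has an explicit error term. For imaginary quadratic $K$, and $g$ supported on one component of $\Omega$, our theorems concern the modular forms of a fixed weight with complex multiplication by $K$.
\item Some natural goals are not reached here. For $k\ge5$ we do not detect the two-swap terms, and we still need the Lindel\"of Hypothesis for $Q^{k/(k-2)}\le X<Q^2$. Theorems~\ref{thm:six} and~\ref{thm:eight} include a short average along the critical line, and Theorem~\ref{thm:eight} has no power saving.
\end{itemize}

\noindent\emph{Outline of the article.} Section~\ref{sec:notation} contains notation and preliminary lemmas, and Section~\ref{sec:recipe} discusses the recipe. Section~\ref{sec:setup} states the proposition behind all three theorems. We prove the reciprocity formula in Section~\ref{sec:reciprocity}, evaluate the diagonal term in Section~\ref{sec:diagonal}, and treat the off-diagonal terms in Sections~\ref{sec:continuation} and~\ref{sec:oneswap}. The theorems are deduced in Section~\ref{sec:finish}. The appendix proves the mean value estimates.

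\section{Notation, conventions, and preliminaries}\label{sec:notation}

Absolute values $|\cdot|_v$ are normalized so that the product formula holds, and $n_v=[K_v:\mathbb R]$ for $v\mid\infty$. On $K_\fp^\times$ we give the unit group $\mathcal O_\fp^\times$ volume $1$, so that $1+\fp^c$ has volume $1/\phi(\fp^c)$ for $c\ge1$. For $v\mid\infty$ we take $d^\times x=dx/|x|_v$, where $dx$ is Lebesgue measure on $\mathbb R$ and twice Lebesgue measure on $\mathbb C$. Character groups carry the dual measures, and $\widehat f(\chi)=\int f(x)\chi(x)\,d^\times x$.

By \cite{Tate}, the idele classes of norm one have volume $\kappa=\varrho\sqrt D$. Hence $d\chi=dt/(2\pi\kappa)$ on each line $\{\chi|\cdot|^{it}\}$. We normalize the measure on $\Omega^0$ by $d\omega=d\omega_0\,dt/(2\pi\kappa)$. The characters $|\cdot|^{it}$ are called \emph{principal}.

If $\omega_v=\operatorname{sgn}^j|\cdot|_v^{it}$ at a real place, put $\|\omega_v\|=1+|t|$. If $\omega_v=e^{ij\arg}|\cdot|_v^{it}$ at a complex place, put $\|\omega_v\|=1+|t|+|j|$. Let $C(\omega)=\prod_v\|\omega_v\|^{n_v}$ and $C(\chi)=q(\chi)C(\chi_\infty)$. A \emph{box} is a set
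\[
\cB=\{\chi\in\fX:R\le q(\chi)<2R,\ T_v\le\|\chi_v\|<2T_v\text{ for all }v\mid\infty\},
\]
where $R$ and the $T_v$ belong to $\{1,2,4,\dots\}$. Its \emph{size} is $Y=R\prod_vT_v^{n_v}$. There are $O((\log2Y)^n)$ boxes of size $Y$.

\begin{glh}
We have $L(\half,\chi)\ll_\varepsilon C(\chi)^\varepsilon$ for all $\chi\in\fX$.
\end{glh}

Throughout, $m$ is as in Theorem~\ref{thm:general}, with $m=4$ if GLH is assumed, and
\[
\theta=\frac12-\frac1m\ge\frac14.
\]
The number $\delta>0$ is fixed and sufficiently small in terms of $|A|$ and $|B|$. Implied constants may depend on $K$, $|A|$, $|B|$, $\delta$, and $\varepsilon$. Complex variables stay in bounded vertical strips. We write $F\prec G$ if $F\ll G$ up to a factor that grows at most polynomially in their imaginary parts. A function on a closed region is called holomorphic if it is continuous there and holomorphic in the interior.

The next three lemmas are proved in the appendix. The first is a form of the large sieve inequalities of Gallagher \cite{Gal}, Huxley \cite{Hux1}, and Duke \cite{Duke}.

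\begin{lemma}\label{lem:sieve}
For a box $\cB$ of size $Y$ and any complex numbers $a_\fn$,
\[
\int_\cB\Big|\sum_{\N\fn\le N}a_\fn\chi(\fn)\Big|^2d\chi\ll(Y^2+N)\sum_\fn|a_\fn|^2.
\]
In particular, $\cB$ has measure $O(Y^2)$.
\end{lemma}

\begin{lemma}\label{lem:shifted}
Let $E$ be a multiset of $r\ge4$ complex numbers $e$ with $|\re e|\le\nu$ and $|\im e|\le\tau$, where $0<\nu\le1/20$. For a box $\cB$ of size $Y$,
\[
\int_\cB\prod_{e\in E}|L(\half+e,\chi)|^2d\chi\ll_r(1+\tau)^{O_r(1)}Y^{\frac r2+O_r(\nu)}\prod_{e,e'\in E}\Big(1+\frac1{\nu+|\im(e-e')|}\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:mean}
Suppose that all shifts have modulus at most $\delta$. Let $E$ be $A$ or $B$, and let $V_0$ be a fixed smooth function supported in $[\frac12,2]$.

\textup{(a)} If $\cB'$ is the set of non-principal characters in a box of size $Y$, and $N\ge1$, then
\[
\int_{\cB'}\Big|\sum_\fn\frac{\tau_E(\fn)\chi(\fn)}{\N\fn^{\frac12+s}}V_0\Big(\frac{\N\fn}N\Big)\Big|^2d\chi\prec N^{4\delta-2\re s}Y^{\delta/4}\big(Y^2+\min(N,Y^{m/2})\big).
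\]

\textup{(b)} If $\sigma\ge\frac12+\theta+\delta$, $|\sigma-1|\ge\delta$, and $T\ge1$, then $\int_{-T}^T|\zeta_K(\sigma+it)|^{2|E|}dt\ll T^{n(1+\delta/4)}$.
\end{lemma}

Lemma~\ref{lem:mean} is the only place where GLH can enter. We also need the beta integral over a local field, which is classical (see \cite{GGPS}). We write $\zeta_v$, $L_v$, and $q_v$ for the local zeta factors, $L$-factors, and norms of conductors, with $q_v=1$ for $v\mid\infty$.

\begin{lemma}\label{lem:beta}
Let $\chi$ be a unitary character of $K_v^\times$ and let $0<\re a,\re b<\frac12$. Then, with absolute convergence,
\[
\int_{K_v^\times}\chi^{-1}(x)|x|_v^{\frac12-a}|1-x|_v^{a+b-1}d^\times x=c_v\frac{\zeta_v(a+b)}{\zeta_v(1-a-b)}X_v(\chi),
\]
where $c_\fp=\zeta_\fp(1)$, $c_v=1$ for $v\mid\infty$, and
\[
X_v(\chi)=q_v(\chi)^{-a-b}\frac{L_v(\frac12-a,\chi^{-1})L_v(\frac12-b,\chi)}{L_v(\frac12+a,\chi)L_v(\frac12+b,\chi^{-1})}.
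\]
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the standard additive Fourier transform on $K_v$, with its self-dual measure $dx$. Let $d_v$ be the norm of the local different, with $d_v=1$ for $v\mid\infty$. Then $d^\times x=c_vd_v^{1/2}dx/|x|$. For a quasi-character $\pi$ of exponent in $(0,1)$, Tate's local functional equation \cite{Tate} says that $\int(\mathcal Ff)\pi\,dx/|x|=\Gamma(\pi)\int f\pi^{-1}dx$, where
\[
\Gamma(\chi^{-1}|\cdot|^{1-s})=\epsilon_v(\chi)(q_v(\chi)d_v)^{\frac12-s}\frac{L_v(1-s,\chi^{-1})}{L_v(s,\chi)},\qquad\epsilon_v(1)=1.
\]
Take $\pi_1=\chi^{-1}|\cdot|^{1/2-a}$, $\pi_2=|\cdot|^{a+b}$, and $f\in C_c^\infty(K_v^\times)$. We evaluate
\[
\iint\mathcal Ff(x+y)\pi_1(x)\pi_2(y)\frac{dx\,dy}{|xy|}
\]
in two ways: by applying the functional equation in $x$ and then in $y$, and by using $x+y$ as a variable. This gives
\[
\int\pi_1(x)\pi_2(1-x)\frac{dx}{|x||1-x|}=\frac{\Gamma(\pi_1)\Gamma(\pi_2)}{\Gamma(\pi_1\pi_2)},
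\]
which is the stated formula.
\end{proof}

\section{The CFKRS recipe for Hecke \texorpdfstring{$L$}{L}-functions}\label{sec:recipe}

Following \cite{CFKRS}, one applies \eqref{FE} to equally many factors from $A$ and from $B$, so that the root numbers cancel, and one keeps the diagonal terms $\fm\fh=\fn\fk$. The local components of $\chi$ are then treated as independent. There are $\phi^*(\fp^f)=\phi(\fp^f)-\phi(\fp^{f-1})$ characters of $\mathcal O_\fp^\times$ with conductor $\fp^f$, and
\begin{equation}\label{count}
1+\sum_{f\ge1}\frac{\phi^*(\fp^f)}{p^{fw}}=\frac{(1-p^{-w})^2}{1-p^{1-w}}.
\end{equation}
At $w=2$ this equals $1+p^{-1}-p^{-2}-p^{-3}$. Taking the residue at $w=2$ in the sum over conductors leads to \eqref{Mell} and to Conjecture~\ref{conj}. The next lemma gives the analytic properties of the prediction.

\begin{lemma}\label{lem:recipe}
Suppose that the real parts of all shifts have modulus at most $\frac14-\delta$. Then $\cA(A,B)$ is the product of $\prod_{\alpha,\beta}\zeta_K(1+\alpha+\beta)$ and a holomorphic function of the shifts that is $\ll\N(\fh\fk)^\delta$. Each $\cM_\ell(A,B)$ is holomorphic away from the hyperplanes $\alpha+\beta=0$, and $\sum_\ell\cM_\ell(A,B)$ is holomorphic throughout the region.
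\end{lemma}

\begin{proof}
The expression $(1-1/p)F_\fp\prod_{\alpha,\beta}(1-p^{-1-\alpha-\beta})$ is $1+O(p^{-1-\delta})$ if $\fp\nmid\fh\fk$ and is $O(1)$ otherwise. This proves the first assertion.

List $A\cup B^-$ as $x_1,x_2,\dots$. The pairs $(U,U')$ correspond to the index sets $I$ of cardinality $|A|$, the swapped multisets being $\{x_i:i\in I\}$ and $\{-x_j:j\notin I\}$. We have $\Sigma=\sum_{\alpha\in A}\alpha-\sum_{i\in I}x_i$. Since $\sX(s,\omega)\sX(1-s,\omega^{-1})=1$, the product of the factors $\sX$ in \eqref{Mell} is
\[
\prod_{\alpha\in A}\sX(\half+\alpha,\omega)\prod_{i\in I}\sX(\half+x_i,\omega)^{-1}.
\]
The term indexed by $I$ has at most simple poles along $x_i=x_j$, for $i\in I$ and $j\notin I$. The term obtained by exchanging $i$ and $j$ has the opposite residue. This exchange preserves $\ell$ if $x_i$ and $x_j$ both come from $A$ or both come from $B^-$.
\end{proof}

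We call the shifts \emph{separated at scale $\delta$} if $|x_i|=4^{-i}\delta$ for each $i$. In that case every nontrivial combination of them with coefficients $0,\pm1$ is $\asymp\delta$ in modulus. By the maximum principle, a bound for a holomorphic function of separated shifts holds throughout the corresponding polydisc. This device is also used in \cite{BT}.

\section{Initial setup and outline of the proof}\label{sec:setup}

All three theorems come from one estimate to the right of the critical line.

\begin{prop}\label{prop:main}
Let $\re s=\theta+5\delta$, let all shifts have modulus at most $4^{-|A|-|B|}\delta$, and let $g$ be admissible of width $\frac14+3\delta$. Then
\[
M(A_s,B_s)-\cM_0(A_s,B_s)-\cM_1(A_s,B_s)\prec Q^{1+\delta}\N(\fh\fk)^{\frac14+2\delta}.
\]
For $W$ supported in a fixed compact set, and for some fixed $J$, the bound is linear in the $C^J$-norm of $W$ and in the supremum of $C(\omega)^J|g|$ over the region of admissibility. Moreover, $\cM_0(A_s,B_s)$ and $\cM_1(A_s,B_s)$ are holomorphic and of polynomial growth for $\frac18\le\re s\le\theta+5\delta$.
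\end{prop}

Until the end of Section~\ref{sec:oneswap}, we assume that the shifts are separated at scale $\delta$ and that
\begin{equation}\label{special}
g=\widehat\Phi_\infty,\qquad\Phi_\infty(x)=\varphi(x/y).
\end{equation}
Here $y\in K_\infty^\times$, and $\varphi$ is smooth and supported in a fixed compact subset of $K_\infty^\times$. Our estimates will be linear in a $C^J$-norm of $\varphi$. We measure all the twists together by
\[
H=\N(\fh\fk)H_\infty,\qquad H_\infty=\prod_{v\mid\infty}\max(|y|_v,|y|_v^{-1}).
\]

Let $u$ and $z$ be complex variables with $1+\delta\le\re u\le3$. Put $\rho=1-z$ and $\Theta_\fp(e)=\Theta_\fp(e;A_s,B_s)$. For $\fp\mid\fh\fk$, define $\Phi_\fp(x)=\Theta_\fp(\ord x-e_\fp)$ on $K_\fp^\times$. For the other primes, define
\begin{equation}\label{Phip}
\Phi_\fp(x)=\Theta_\fp(\ord x)+\mathbf 1_{\mathcal O_\fp^\times}(x)\Big(-1+(1-p^{-u})\sum_{0\le c\le\ord(x-1)}a_c\Big),
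\end{equation}
where $a_0=1$ and $a_c=p^{c\rho}-p^{-u}p^{(c-1)\rho}$ for $c\ge1$. Let $\Phi=\Phi_\infty\prod_\fp\Phi_\fp$.

The indicator function of $1+\fp^c$ has transform $1/\phi(\fp^c)$ at the characters of conductor dividing $\fp^c$, and $0$ at all others. If $u=z=w$, then $a_c=\phi(\fp^c)p^{-cw}$. Hence, for $\re s$ large,
\begin{equation}\label{hatPhi}
\widehat\Phi(\chi)=q(\chi)^{-w}g(\chi_\infty)\chi(\fh)\overline\chi(\fk)L_{A_s,B_s}(\chi)\qquad(u=z=w).
\end{equation}
The variable $u$ carries the M\"obius inversions needed to count primitive characters. Keeping it fixed allows us to move $z$ past the critical strip.

By Poisson summation, the integral of \eqref{hatPhi} over $\fX$ is the sum of the diagonal term $\Phi(1)$ and the off-diagonal terms
\[
Z(s,u,z)=\sum_{\gamma\in K^\times\smallsetminus\{1\}}\Phi(\gamma).
\]
The switch to the complementary modulus consists in replacing $\Phi$ by $\Psi=\Psi_\infty\prod_\fp\Psi_\fp$, where
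\[
\Psi_\fp(x)=\Phi_\fp(x)\bigg(\frac{|x-1|_\fp}{|x|_\fp^{1/2}}\bigg)^\rho,\qquad
\Psi_\infty(x)=\Phi_\infty(x)\prod_{v\mid\infty}\bigg(\frac{|x-1|_v}{|x|_v^{1/2}}\bigg)^\rho.
\]
The product formula gives $\Psi(\gamma)=\Phi(\gamma)$ for $\gamma\ne1$. We will see that $\widehat\Psi$ has the same shape as $\widehat\Phi$, with $(s_1,z_1)$ replaced by $(s_2,z_2)$, where
\begin{equation}\label{sz}
(s_1,z_1)=(s,z),\qquad(s_2,z_2)=\Big(s-\frac{1-z}2,\,2-z\Big).
\end{equation}
Thus $Z$ is a moment of $L$-functions both for $\re z>2$ and for $\re z<0$. Interpolating between these half-planes continues $Z$ to the region that we need. The principal characters on the second side produce poles at $z=2-2s-\alpha-\beta$, and the residues are exactly the one-swap terms.

\section{The reciprocity formula}\label{sec:reciprocity}

Dividing each local transform by the corresponding Euler factor, we write
\[
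\widehat\Phi(\chi)=L_{A_{s_1},B_{s_1}}(\chi)E_1(\chi),\qquad\widehat\Psi(\chi)=L_{A_{s_2},B_{s_2}}(\chi)E_2(\chi).
\]

\begin{lemma}\label{lem:local}
Let $j\in\{1,2\}$ and $\chi\in\fX$. The product defining $E_j(\chi|\cdot|^\lambda)$ converges absolutely and is holomorphic in $s,u,z,\lambda$ when
\[
\re s_j\ge3\delta,\qquad1+\delta\le\re z_j\le3,\qquad|\re\lambda|\le\tfrac13.
\]
In this region, for real $\lambda$,
\[
E_j(\chi|\cdot|^\lambda)\prec H^{|\lambda|+\re(s-s_j)+\delta}\,C(\chi)^{\frac\delta2-\min(\re z_j,\,2+\delta)}.
\]
\end{lemma}

\begin{proof}
Let $\fp^f$ be the conductor of $\chi_\fp$, and let $L_\fp$ be the Euler factor of $L_{A_{s_j},B_{s_j}}(\chi|\cdot|^\lambda)$. Then $|L_\fp|\asymp1$. All local transforms below are evaluated at $\chi|\cdot|^\lambda$.

\emph{The case $j=1$.} Let $\fp\nmid\fh\fk$. Since $a_c/\phi(\fp^c)\ll p^{-c\min(\re z,2+\delta)}$, we have $\widehat\Phi_\fp=L_\fp+O(p^{-1-\delta})$ if $f=0$, and $\widehat\Phi_\fp\ll p^{-f\min(\re z,2+\delta)}$ otherwise. For $\fp\mid\fh\fk$, the transform has modulus $p^{-e_\fp\lambda}|L_\fp|$ if $f=0$ and vanishes otherwise. Finally, $\widehat\Phi_\infty\ll H_\infty^{|\lambda|}C(\chi_\infty)^{-3}$.

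\emph{The case $j=2$.} Now $\delta\le\re\rho\le2$ and $z_2=1+\rho$. First let $\fp\nmid\fh\fk$. If $\ord x=e\ne0$, then $\Psi_\fp(x)=\Theta_\fp(e)p^{|e|\rho/2}$. If $x$ is a unit, then reversing the geometric sums in \eqref{Phip} gives
\[
\Psi_\fp(x)=\Theta_\fp(0)-p^{-u}+\sum_{1\le c\le\ord(x-1)}a'_c,
\]
where
\begin{equation}\label{aprime}
a'_c=(1-p^{-u})^2p^{-c\rho}+(\Theta_\fp(0)-1)\big(p^{-c\rho}-p^{-(c-1)\rho}\big).
\end{equation}
We have $\Theta_\fp(0)-1\ll p^{-1-2\re s+2\delta}\ll p^{-1-\re\rho}$, and so $a_c'\ll p^{-c\re\rho}$. Hence $\widehat\Psi_\fp\ll p^{-f\re z_2}$ if $f\ge1$. If $f=0$, put $\xi=\chi(\fp)p^{-1/2-s_2-\lambda}$ and $\xi'=\chi(\fp)^{-1}p^{-1/2-s_2+\lambda}$. Since $|i-l|=i+l-2\min(i,l)$, we obtain
\begin{equation}\label{unram}
\widehat\Psi_\fp=\sum_{i,l\ge0}\tau_A(\fp^i)\tau_B(\fp^l)\,\xi^i\xi'^{\,l}\,p^{-\rho\min(i,l)}-p^{-u}+\sum_{c\ge1}\frac{a_c'}{\phi(\fp^c)}.
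\end{equation}
The double sum differs from $L_\fp$ only in the terms with $i,l\ge1$, and these contribute $O(p^{-1-2\re s_2+2\delta})$. Thus $\widehat\Psi_\fp=L_\fp+O(p^{-1-\delta})$.

Next let $\fp\mid\fh\fk$. If $f=0$, then
\[
|\widehat\Psi_\fp|\le\sum_{e\in\mathbb Z}|\Theta_\fp(e-e_\fp)|\,p^{|e|\re\rho/2-e\lambda}\ll p^{|e_\fp|(\re\rho/2+|\lambda|)},
\]
because $|e|\le|e-e_\fp|+|e_\fp|$. If $f\ge1$, then only the units contribute. There $\Psi_\fp(x)=\Theta_\fp(-e_\fp)|x-1|_\fp^\rho$, and $\Theta_\fp(-e_\fp)\ll p^{-\re s}\le p^{-\re\rho/2}$. It follows that
\[
\widehat\Psi_\fp\ll p^{-\re\rho/2}p^{-(f-1)\re\rho-f}=p^{\re\rho/2}p^{-f\re z_2}.
\]

At infinity, decompose $\Psi_\infty|\cdot|^\lambda$ smoothly according to the dyadic sizes $\Delta_v$ of $\min(1,|x_v-1|)$, where we use the ordinary modulus. Each piece has $L^1$-norm
\[
\ll H_\infty^{|\lambda|+\re\rho/2}\prod_v\Delta_v^{n_v\re z_2},
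\]
and each invariant derivative at $v$ costs a factor $O((1+|\rho|)/\Delta_v)$. Integration by parts therefore gains $\prod_v(1+\Delta_v\|\chi_v\|)^{-7}$, up to a power of $1+|\rho|$. Since $n_v\re z_2\le6$, summing over the $\Delta_v$ gives $\widehat\Psi_\infty\prec H_\infty^{|\lambda|+\re\rho/2}C(\chi_\infty)^{-\re z_2}$.

In both cases we now multiply the local estimates. The implied constants from the ramified primes and from the primes dividing $\fh\fk$ contribute $O(q(\chi)^{\delta/2}\N(\fh\fk)^\delta)$.
\end{proof}

\begin{prop}[Reciprocity]\label{prop:recip}
For $\re s\ge3$ and $-1\le\re z\le3$, the series $Z(s,u,z)$ converges absolutely. It is holomorphic, and it is bounded for fixed $y,\fh,\fk$. Moreover,
\[
Z(s,u,z)=\begin{cases}\displaystyle\int_\fX L_{A_{s_1},B_{s_1}}(\chi)E_1(\chi)\,d\chi-\Phi(1)&\text{if }\re z\ge2+\delta,\\[3mm]
\displaystyle\int_\fX L_{A_{s_2},B_{s_2}}(\chi)E_2(\chi)\,d\chi&\text{if }\re z\le-\delta.\end{cases}
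\]
\end{prop}

\begin{proof}
In this proof, constants may depend on $y,\fh,\fk$. By \eqref{Phip}, the function $|\Phi_\fp(x)||x-1|_\fp^2/|x|_\fp$ is at most $1+O(p^{-1-\delta})$ on the units and is $O(p^{-2|\ord x|})$ elsewhere. Its product over $\fp$ is therefore bounded by a summable function of the fractional ideal $(x)$. Any translate of the support of $\Phi_\infty$ contains $O(1)$ generators of a given ideal. With the product formula, this proves the assertions about convergence.

If $\re z\ge2+\delta$, then $\Phi_\fp$ is continuous, equals $1+O(p^{-1-\delta})$ on the units, and is $O(p^{-2|\ord x|})$ elsewhere. Thus $\sum_{\gamma\in K^\times}\Phi(\gamma x)$ is a continuous integrable function on $\mathbb A_K^\times/K^\times$. Its transform $\widehat\Phi$ is integrable over $\fX$ by Lemmas~\ref{lem:sieve} and~\ref{lem:local}. Fourier inversion at $x=1$ gives the first formula.

If $\re z\le-\delta$, the same argument applies to $\Psi$, with $\Psi_\fp(1)$ defined by continuity. There is no diagonal term because $\Psi_\infty(1)=0$.
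\end{proof}

Mellin inversion and \eqref{hatPhi} now give, for $\re s\ge3$,
\begin{equation}\label{split}
M(A_s,B_s)=\frac1{2\pi i}\int_{(2+\delta)}\widetilde W(w)Q^w\big(\Phi(1)+Z(s,w,w)\big)\,dw,
\end{equation}
where $\Phi(1)$ is taken at $u=z=w$. When $Q$ is large, the principal characters do not occur on the left. That side is then entire in $s$, and it has polynomial growth by the convexity bound.

\section{The diagonal term}\label{sec:diagonal}

Let $\re s\ge3\delta$. If $\re z\ge2+\delta$, then $\Phi_\fp(1)$ is $1+O(p^{-1-\delta})$ for $\fp\nmid\fh\fk$ and is $O(1)$ otherwise. Hence $\Phi(1)$ is holomorphic there and
\begin{equation}\label{diagbound}
\Phi(1)\ll H^\delta.
\end{equation}
For $u=z=w$ we have
\[
\Phi(1)=\int_\Omega g\,d\omega\ \prod_{\fp\mid\fh\fk}\Theta_\fp(-e_\fp)\prod_{\fp\nmid\fh\fk}\bigg(\Theta_\fp(0)-1+\frac{(1-p^{-w})^2}{1-p^{1-w}}\bigg).
\]
After division by $\zeta_K(w-1)$, this product converges absolutely and is $O(H^\delta)$ for $\re w\ge1+\delta$. We move the line of integration past $w=2$ and find that
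\begin{equation}\label{zeroswap}
\frac1{2\pi i}\int_{(2+\delta)}\widetilde W(w)Q^w\Phi(1)\,dw=\cM_0(A_s,B_s)+O(Q^{1+\delta}H^\delta).
\end{equation}

\section{Analytic continuation of the off-diagonal terms}\label{sec:continuation}

To remove the poles of $Z$, we multiply by
\[
P(s,z)=\prod_{j=1}^2\prod_{\alpha\in A}\prod_{\beta\in B}(2s_j+\alpha+\beta-1)=\prod_{\alpha,\beta}(2s+\alpha+\beta-1)(2s+\alpha+\beta+z-2).
\]
Write $\mu=\max(0,1-\re w)$, and let $\mathcal D$ be the convex region
\[
1+\delta\le\re u\le3,\qquad-2\delta\le\re w\le2+2\delta,\qquad\re s\ge\theta+\frac\mu2+4\delta.
\]

\begin{prop}\label{prop:cont}
The function $P(s,w)Z(s,u,w)$ continues holomorphically to $\mathcal D$, with polynomial growth. If $\re w=1+\delta$ and $\re s=\theta+5\delta$, then
\[
P(s,w)Z(s,u,w)\prec H^{\frac14+2\delta}.
\]
\end{prop}

The rest of this section is the proof. For $\re s\ge4$, Cauchy's theorem gives
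\begin{equation}\label{AFE}
(PZ)(s,u,w)=\frac1{2\pi i}\bigg(\int_{(2+3\delta)}-\int_{(-3\delta)}\bigg)(PZ)\Big(s-\frac{z-w}4,u,z\Big)H^{\frac{z-w}4}e^{(z-w)^2}\frac{dz}{z-w}.
\end{equation}
We insert the two formulas of Proposition~\ref{prop:recip} and continue each resulting term. By \eqref{diagbound}, the term containing $\Phi(1)$ is holomorphic in $\mathcal D$ and is $\prec H^{\delta+(2+3\delta-\re w)/4}$, which is acceptable.

In the integrand of \eqref{AFE}, the variables \eqref{sz} satisfy
\[
s_j=s-\frac{z_j-w}4\qquad(j=1,2),
\]
and Lemma~\ref{lem:local} gives
\begin{equation}\label{Ebound}
H^{\frac{z-w}4}E_j(\chi|\cdot|^\lambda)\prec H^{|\lambda|+\delta+\frac14\re(z_j-w)}C(\chi)^{\frac\delta2-\min(\re z_j,\,2+\delta)}.
\end{equation}
We may therefore treat the two integrals together. Each is taken over the \emph{far line} $\re z_j=2+3\delta$. On this line
\[
\re(z_j-w)\le1+2\mu+3\delta,\qquad\re s_j\ge3\delta.
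\]
For an individual character we may move to the \emph{near line}, which is $\re z_1=\max(1,\re w)+\delta$ or $\re z_2=\max(1,2-\re w)+\delta$. In doing so we stay at distance at least $\delta$ from the pole $z=w$. On the near line
\[
\re(z_j-w)\le2\mu+\delta,\qquad\re s_j\ge\theta+3\delta.
\]

\subsection{The non-principal characters}

While $\re s$ is large, split the Dirichlet series for $A$ and $B$ smoothly into dyadic pieces of lengths $N_1$ and $N_2$. The contribution of each pair $(N_1,N_2)$ is holomorphic in $\mathcal D$. We estimate it by making two choices of contour.

First, on each line $\{\chi|\cdot|^{it}\}$ we replace $it$ by $\lambda+it$. We take $\lambda=\frac14$ if $N_1>HN_2$, we take $\lambda=-\frac14$ if $N_2>HN_1$, and otherwise we take $\lambda=0$. This multiplies our bounds by $\Delta=H^{|\lambda|}(N_2/N_1)^\lambda$. In all three cases,
\begin{equation}\label{Delta}
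\Delta\le1,\qquad\Delta\big(\sqrt{N_1}+\sqrt{N_2}\big)\le2Y_0,\qquad\text{where }Y_0=(N_1N_2H)^{1/4}.
\end{equation}

Second, for the characters in a box of size $Y$ we use the near line if $Y\le Y_0$, and the far line otherwise. We apply \eqref{Ebound}, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:mean}(a). The box contributes
\[
\prec H^\delta(N_1N_2)^{2\delta-\re s}\,Y_0^{2\mu+3\delta}\,Y^{-\delta/4}\cdot\frac\Delta Y\min\Big(1,\frac{Y_0}Y\Big)\prod_{i=1}^2\Big(Y+\min(N_i,Y^{m/2})^{1/2}\Big).
\]
Since $\min(N,Y^{m/2})\le N^{2\theta}Y$, the product over $i$ is at most
\[
Y^2+Y\big(\sqrt{N_1}+\sqrt{N_2}\big)+Y(N_1N_2)^\theta.
\]
By \eqref{Delta} and $\theta\ge\frac14$, the expression after the dot is $\ll Y_0+(N_1N_2)^\theta\ll H^{1/4}(N_1N_2)^\theta$. In $\mathcal D$, the box therefore contributes
\[
\prec H^{\frac14+\frac\mu2+2\delta}(N_1N_2)^{-\delta}Y^{-\delta/4}.
\]
The sum over the boxes and over $N_1,N_2$ converges. This proves the required continuation and bound for the non-principal characters.

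\subsection{The principal characters}

Their contribution to the $j$th formula of Proposition~\ref{prop:recip} is
\[
J_j=\frac1{2\pi i\kappa}\int_{(0)}T_j(\lambda)\,d\lambda,
\]
where
\[
T_j(\lambda)=E_j(|\cdot|^\lambda)\prod_{\alpha\in A}\zeta_K(\half+\alpha+s_j+\lambda)\prod_{\beta\in B}\zeta_K(\half+\beta+s_j-\lambda).
\]
Suppose that $\re z_j\ge1+\delta$. Then $E_j(|\cdot|^\lambda)$ decays at least like $|\im\lambda|^{-n(1+\delta/2)}$. By Lemma~\ref{lem:mean}(b) and H\"older's inequality, all the $\lambda$-integrals below converge absolutely and have polynomial growth in $s_j$.

The definition of $J_j$ is valid for $\re s_j\ge\frac12+2\delta$. Moving the line to $\re\lambda=-6\delta$ gives the continuation
\begin{equation}\label{Jcont}
\kappa J_j=\sum_{\alpha\in A}\operatorname*{Res}_{\lambda=\frac12-\alpha-s_j}T_j(\lambda)+\frac1{2\pi i}\int_{(-6\delta)}T_j(\lambda)\,d\lambda
\end{equation}
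to $|\re s_j-\frac12|\le3\delta$. When $\re s_j\le\frac12-2\delta$, we move the line back to $\re\lambda=0$ and cross the poles $\lambda=\beta+s_j-\frac12$. The resulting expression is valid for $\theta+3\delta\le\re s_j\le\frac12-2\delta$. The residue attached to $\alpha$ is
\begin{equation}\label{alphares}
\varrho\,E_j\big(|\cdot|^{\frac12-\alpha-s_j}\big)\prod_{\alpha'\ne\alpha}\zeta_K(1+\alpha'-\alpha)\prod_{\beta\in B}\zeta_K(\alpha+\beta+2s_j),
\end{equation}
and the residues attached to $B$ are similar. All their poles are cancelled by $P$. We have used only points with $|\re\lambda|\le\frac14$. By \eqref{Ebound}, the function $PJ_j$ is holomorphic for $\re s_j\ge\theta+3\delta$, and
\[
H^{\frac{z-w}4}PJ_j\prec H^{\frac14+\delta+\frac14\re(z_j-w)}.
\]

In \eqref{AFE}, we move the contribution of $J_j$ to the near line while $\re s$ is large. Locally in $w$ this line may be kept fixed. The preceding discussion then continues the contribution to $\mathcal D$, and bounds it by $\prec H^{1/4+\mu/2+2\delta}$. This completes the proof of Proposition~\ref{prop:cont}.\qed

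\section{Extracting the one-swap terms}\label{sec:oneswap}

By Proposition~\ref{prop:cont}, the identity \eqref{split} continues to $\re s=\theta+5\delta$. In the integral of $Z$, we move the line to $\re w=1+\delta$, where $|P(s,w)|\gg1$. We cross at most simple poles, at the distinct points $w=2-2s-\alpha-\beta$. With \eqref{zeroswap}, this gives
\begin{equation}\label{almost}
M(A_s,B_s)-\cM_0(A_s,B_s)-\sum_{\alpha,\beta}\operatorname*{Res}_{w=2-2s-\alpha-\beta}\widetilde W(w)Q^wZ(s,w,w)\prec Q^{1+\delta}H^{\frac14+2\delta}.
\end{equation}
We show that the sum of the residues equals $\cM_1(A_s,B_s)$.

\subsection{The residue as a product of local integrals}

Fix $\alpha\in A$ and $\beta\in B$, and put $a=\alpha+s$ and $b=\beta+s$. We work on the hyperplane $z=w=2-a-b$, at first with $u$ independent. There $\rho=a+b-1$ and $s_2=(1-\alpha-\beta)/2$. The transform of $\Psi_\fp$ at $|\cdot|^{1/2-\alpha-s_2}$ is
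\[
I_\fp=\int_{K_\fp^\times}\Phi_\fp(x)|x|_\fp^{\frac12-a}|1-x|_\fp^{a+b-1}d^\times x,
\]
and we define $I_\infty$ in the same way. Put
\[
G=\prod_{\alpha'\ne\alpha}\zeta_K(1+\alpha'-\alpha)\prod_{\beta'\ne\beta}\zeta_K(1+\beta'-\beta),
\]
and let $G_\fp$ be the same expression with $\zeta_\fp$ in place of $\zeta_K$.

\begin{lemma}\label{lem:residue}
On the part of this hyperplane that lies in $\mathcal D$,
\begin{equation}\label{residue}
\operatorname*{Res}_{w=2-a-b}Z(s,u,w)=\frac{\varrho^2}\kappa\,G\,\zeta_K(a+b)\,I_\infty\prod_\fp\frac{I_\fp}{\zeta_\fp(1)^2G_\fp\,\zeta_\fp(a+b)}.
\end{equation}
The product converges absolutely and uniformly for $-2\delta\le\re w\le\frac74$, whether or not the shifts are separated.
\end{lemma}

\begin{proof}
First suppose that $-2\delta\le\re w\le-\delta$. The second formula of Proposition~\ref{prop:recip} continues in $s$ to $\re s_2\ge\theta+4\delta$. Its non-principal part is holomorphic there, by Lemmas~\ref{lem:mean}(a) and~\ref{lem:local} and a dyadic decomposition. Its principal part is $J_2$. By \eqref{Jcont}, the pole comes only from the factor $\zeta_K(\alpha+\beta+2s_2)$ in \eqref{alphares}. Since $2s_2=2s+w-1$, this proves \eqref{residue} in the present range. The factors $\zeta_K(a+b)$ and $\zeta_\fp(a+b)$ cancel here, because $\re(a+b)>2$.

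We next prove the assertion about convergence. We have $\re\rho\ge-\frac34$, so $I_\infty$ and each $I_\fp$ converge absolutely and are holomorphic. Let $\fp\nmid\fh\fk$, and consider \eqref{unram}. Now $\xi=p^{\alpha-1}$, $\xi'=p^{\beta-1}$, and
\[
L_\fp=\zeta_\fp(1)^2G_\fp=1+O(p^{-1+2\delta}).
\]
The double sum is $L_\fp+O(p^{-5/4+4\delta})$. Also $\Theta_\fp(0)-1\ll p^{-5/4+4\delta}$, so by \eqref{aprime} the sum over $c$ is $\zeta_\fp(1+\rho)-1+O(p^{-5/4+4\delta})$. Since $\zeta_\fp(1+\rho)-1\ll p^{-1/4}$, we obtain
\[
I_\fp=L_\fp\,\zeta_\fp(a+b)\big(1+O(p^{-1-\delta})\big).
\]
Thus the right side of \eqref{residue} is meromorphic for $-2\delta\le\re w\le\frac74$. The hyperplane meets $\mathcal D$ in a convex set on which $\re w<\frac32$, and so \eqref{residue} holds there by analytic continuation.
\end{proof}

\subsection{Matching the residue with the recipe}

Now take $\re s=\theta+5\delta$ and $u=w$. Then $0<\re a,\re b<\frac12$. We insert $\Phi_v(x)=\int\widehat\Phi_v(\chi)\chi^{-1}(x)\,d\chi$ into each local integral and apply Lemma~\ref{lem:beta}. Writing $\zeta_\infty=\prod_{v\mid\infty}\zeta_v$, we get
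\begin{equation}\label{Iinfty}
I_\infty=\frac{\zeta_\infty(a+b)}{\zeta_\infty(1-a-b)}D^{a+b}\int_\Omega g(\omega)\sX(\half+a,\omega)\sX(\half+b,\omega^{-1})\,d\omega
\end{equation}
and
\begin{equation}\label{Ip}
I_\fp=\frac{\zeta_\fp(1)\zeta_\fp(a+b)}{\zeta_\fp(1-a-b)}\int\widehat\Phi_\fp(\chi)X_\fp(\chi)\,d\chi.
\end{equation}
To justify the interchange in \eqref{Ip}, note that the part of $\Phi_\fp$ of conductor $\fp^f$, for $f\ge1$, is $O(p^{f(1-\re w)})$. It is supported on the units with $\ord(x-1)\ge f-1$. Its contribution to the absolute integral is therefore $O_\fp(p^{-f})$.

Let $A'=A_s\smallsetminus\{a\}\cup\{-b\}$ and $B'=B_s\smallsetminus\{b\}\cup\{-a\}$. For unramified $\chi$, multiplication by $X_\fp(\chi)$ turns the Euler factor of $L_{A_s,B_s}$ into that of $L_{A',B'}$. These characters therefore contribute $\Theta_\fp(-e_\fp;A',B')$ to the integral in \eqref{Ip}. The ramified characters contribute nothing if $\fp\mid\fh\fk$. Otherwise they contribute
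\[
\sum_{f\ge1}\phi^*(\fp^f)p^{-f(w+a+b)}=\sum_{f\ge1}\phi^*(\fp^f)p^{-2f}.
\]
By \eqref{count}, the integral in \eqref{Ip} is exactly $F_\fp(A',B')$.

We substitute \eqref{Iinfty} and \eqref{Ip} into \eqref{residue}, and use $\kappa=\varrho\sqrt D$ and the functional equation
\[
\frac{\zeta_\infty(a+b)\zeta_K(a+b)}{\zeta_\infty(1-a-b)}=D^{\frac12-a-b}\zeta_K(1-a-b).
\]
The residue becomes the product of the integral over $\Omega$ in \eqref{Iinfty} and
\begin{equation}\label{Aswap}
\varrho\,G\,\zeta_K(1-a-b)\prod_\fp\frac{(1-1/p)F_\fp(A',B')}{G_\fp\,\zeta_\fp(1-a-b)}.
\end{equation}

The local identity \eqref{Ip} holds throughout $\frac15\le\re s\le\theta+5\delta$. By Lemma~\ref{lem:residue}, the product in \eqref{Aswap} converges uniformly in that strip. For $\re s<\frac14-2\delta$, the expression \eqref{Aswap} equals $\cA(A',B')$ as defined in Lemma~\ref{lem:recipe}, since the remaining zeta factors have absolutely convergent Euler products. Hence \eqref{Aswap} continues $\cM_1(A_s,B_s)$ to $\re s\le\theta+5\delta$, with polynomial growth. The residues along $\alpha=\alpha'$ and $\beta=\beta'$ still cancel, by analytic continuation. We conclude that the sum of the residues in \eqref{almost} is $\cM_1(A_s,B_s)$.

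\section{Finishing the proofs}\label{sec:finish}

\subsection{Proof of Proposition~\ref{prop:main}}

For separated shifts and weights of the form \eqref{special}, we have proved the estimate with $H$ in place of $\N(\fh\fk)$. Let $g$ be admissible of width $\frac14+3\delta$. Shifting contours shows that its inverse transform, together with any fixed number of invariant derivatives, is
\[
\ll\prod_{v\mid\infty}\max(|x|_v,|x|_v^{-1})^{-\frac14-3\delta}.
\]
A smooth dyadic partition of unity therefore writes $g$ as a sum of weights \eqref{special} in which $\varphi$ has $C^J$-norm $O(H_\infty^{-1/4-3\delta})$. The sum of $H_\infty^{-\delta}$ over the partition converges. Finally, the difference in Proposition~\ref{prop:main} is holomorphic in the shifts, so the maximum principle removes the assumption that they are separated.\qed

\subsection{Proof of Theorem~\ref{thm:general}}

Apply Mellin inversion to both copies of $V$, and move both lines to real part $\theta+5\delta$. Write the two variables as $s+it$ and $s-it$. Every $\chi\in\fX$ is uniquely $\chi_0|\cdot|^{it}$ with $\chi_0\in\fX^0$, so
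\begin{equation}\label{Sint}
\mathcal S(\fh,\fk)=\frac{2\kappa}{2\pi i}\int_{(\theta+5\delta)}X^{2s}M(A_s,B_s)\,ds,
\end{equation}
where $M$ is formed with the weight
\[
g_s(\omega_0|\cdot|^{it})=g(\omega_0)\widetilde V(s+it)\widetilde V(s-it)\Big(\frac{\N\fh}{\N\fk}\Big)^{it}\qquad(\omega_0\in\Omega^0).
\]
Since $\re s\ge\frac14+5\delta$ and $g$ has width $1$, this weight is admissible of width $\frac14+3\delta$. Its norm in Proposition~\ref{prop:main} is
\[
\ll_j(1+|s|)^{-j}\max\Big(\frac{\N\fh}{\N\fk},\frac{\N\fk}{\N\fh}\Big)^{\frac14+3\delta}
\]
for every $j$. Replacing $M$ by $\cM_0+\cM_1$ in \eqref{Sint} therefore produces an error
\[
\ll Q^{1+\delta}X^{2\theta+10\delta}\max(\N\fh,\N\fk)^{\frac12+5\delta}.
\]
In the main terms, we move the line to $\re s=\frac18$. The definition of $\Theta_\fp$ gives $\cA(A_{it},B_{-it})=(\N\fh/\N\fk)^{it}\cA(A,B)$, and the same holds for the swapped multisets. Undoing the change of variables then gives $\mathcal I_0+\mathcal I_1$. Since $2\theta=1-2/m$ and $\delta$ is arbitrary, the theorem follows.\qed

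\subsection{Proof of Theorem~\ref{thm:six}}

Let $|A|=|B|=k$ with $k\in\{3,4\}$, so that $\theta=\frac14$. Put $\sigma_0=\frac14-2\delta$ and
\[
\cE(s)=M(A_s,B_s)-\sum_{\ell=0}^k\cM_\ell(A_s,B_s).
\]
By Lemma~\ref{lem:recipe}, $\cE$ is holomorphic for $|\re s|\le\sigma_0$, and it has polynomial growth there. We claim that for $1\le\Lambda\le Q^{2k}$,
\begin{align}
\int_{(\sigma_0)}\cE(s)\Lambda^se^{s^2}\frac{ds}s&\ll Q^{1+12\delta}\big(\Lambda\,\N(\fh\fk)\big)^{\frac14+5\delta},\label{right}\\
\int_{(-\sigma_0)}\cE(s)\Lambda^se^{s^2}\frac{ds}s&\ll Q^{1+12\delta}\big(Q^{2k}\Lambda^{-1}\N(\fh\fk)\big)^{\frac14+5\delta}.\label{left}
\end{align}

For $\ell\ge2$ and $\re s=\sigma_0$, Lemma~\ref{lem:recipe} and the maximum principle give $\cM_\ell(A_s,B_s)\prec Q^{1+12\delta}\N(\fh\fk)^\delta$. In the integral of $M-\cM_0-\cM_1$, we move the line to $\re s=\frac14+5\delta$ and apply Proposition~\ref{prop:main}. This proves \eqref{right}.

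For \eqref{left}, let $\Sigma_0$ be the sum of all the shifts. By \eqref{FE},
\begin{equation}\label{reflect}
M(A_{-s},B_{-s})=Q^{2ks-\Sigma_0}M\big((B^-)_s,(A^-)_s\big),
\end{equation}
where the moment on the right is formed with the weights
\[
x^{2ks-\Sigma_0}W(x)\qquad\text{and}\qquad g(\omega)\prod_{\alpha\in A}\sX(\half+\alpha-s,\omega)\prod_{\beta\in B}\sX(\half+\beta-s,\omega^{-1}).
\]
For $0\le\re s\le\frac12$ the second weight is admissible of width $\frac14+3\delta$. Both weights are holomorphic in $s$, with norms of polynomial growth. The main terms satisfy \eqref{reflect} as well. Indeed, by \eqref{Mell}, the term that swaps $(U,U')$ on the left equals the term that swaps $((B\smallsetminus U')^-,(A\smallsetminus U)^-)$ on the right. The proof of \eqref{right}, with $Q^{2k}/\Lambda$ in place of $\Lambda$, therefore gives \eqref{left}.

Now let $k=3$ and $\Lambda=Q^3$. The difference of the two integrals is $2\pi i\,\cE(0)$. Hence $\cE(0)\ll Q^{7/4+27\delta}\N(\fh\fk)^{1/4+5\delta}$, which proves the theorem.\qed

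\subsection{Proof of Theorem~\ref{thm:eight}}

Let $k=4$, $\fh=\fk=(1)$, and $\mathcal L=\log Q$. Fix a small $\eta>0$, and put $\delta=\eta/200$ and $\Lambda_\pm=Q^{4\pm\eta}$. By the residue theorem,
\[
2\pi i\,\cE(0)=\int_{(\sigma_0)}\cE(s)\Lambda_-^se^{s^2}\frac{ds}s-\int_{(-\sigma_0)}\cE(s)\Lambda_+^se^{s^2}\frac{ds}s+\int_{(0)}\cE(s)\frac{\Lambda_+^s-\Lambda_-^s}se^{s^2}ds.
\]
By \eqref{right} and \eqref{left}, the first two integrals are $O_\eta(Q^{2+32\delta-\eta/4})=O_\eta(Q^2)$. For the third we show that, for real $\tau$,
\begin{equation}\label{central}
\cE(i\tau)\prec Q^2\mathcal L^8\min\big(\mathcal L,1+|\tau|^{-1}\big)^8,
\end{equation}
with constants independent of $\eta$.

The modulus of $L_{A_{i\tau},B_{i\tau}}(\chi)$ is a product of eight values $|L(\frac12+e,\chi)|$. Four of them have $e=i\tau+O(1/\mathcal L)$, and four have $e=-i\tau+O(1/\mathcal L)$. Divide them into two groups, each containing two values of each kind, and apply the Cauchy--Schwarz inequality. Lemma~\ref{lem:shifted} with $r=4$ and $\nu\asymp1/\mathcal L$ shows that $M(A_{i\tau},B_{i\tau})$ satisfies the bound in \eqref{central}. The sum over the boxes converges by the rapid decay of $g$.

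For the main terms we use Lemma~\ref{lem:recipe} and the maximum principle, with shifts separated at a scale $\asymp1/\mathcal L$. Let $C_1$ be a large constant. If $|\tau|\le C_1/\mathcal L$, we absorb $i\tau$ into the shifts, and each of the sixteen zeta factors is $O(\mathcal L)$. If $|\tau|>C_1/\mathcal L$, then an $\ell$-swap term has $(4-\ell)^2+\ell^2\ge8$ factors $\zeta_K(1\pm2i\tau+O(1/\mathcal L))$, each of which is $\prec1+|\tau|^{-1}$. Its other zeta factors are $O(\mathcal L)$. This proves \eqref{central}.

Since $|\Lambda_+^{i\tau}-\Lambda_-^{i\tau}|\le2\eta\mathcal L|\tau|$, the third integral is
\[
\ll\eta\mathcal L\cdot Q^2\mathcal L^8\cdot\mathcal L^7=\eta Q^2\mathcal L^{16}.
\]
We let $Q\to\infty$ and then $\eta\to0$ to obtain the theorem.\qed

\medskip

It remains to deduce \eqref{leading}. Replace each shift $x$ by $x/\mathcal L$. By Lemma~\ref{lem:recipe}, the quotient of $\sum_\ell\cM_\ell$ by $Q^2\mathcal L^{k^2}$ tends to
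\[
a_k\widetilde W(2)\int_\Omega g\,d\omega\ \sum_{|U|=|U'|}e^{-\Sigma(U,U')}\prod_{\substack{\alpha\in A\smallsetminus U\cup U'^-\\ \beta\in B\smallsetminus U'\cup U^-}}\frac1{\alpha+\beta}.
\]
The convergence is uniform for separated shifts, and so it also holds at the origin. There the last sum equals the random matrix constant $\prod_{j=0}^{k-1}j!/(k+j)!$ (see \cite{KS} and \cite[Section~2.7]{CFKRS}). This is $42/9!$ for $k=3$ and $24024/16!$ for $k=4$.

\appendix

\section{Proofs of the mean value estimates}

\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
Put $T=\prod_vT_v^{n_v}$. Choose a smooth $f\ge0$ on $K_\infty^\times$ with $\int f=1$ and $\int f^2\ll T$, supported where $|x_v-1|\le c/T_v$ for all $v$. If $c$ is small, then $|\widehat f(\chi_\infty)|\ge\frac12$ on $\cB$. For a primitive character $\psi$ of $(\mathcal O/\fq)^\times$, extended by zero, define
\[
f_\psi(x)=f(x_\infty)\,a_{(x)}\,\overline\psi(x\bmod\fq)
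\]
on the ideles whose ideal $(x)$ is integral of norm at most $N$, and put $f_\psi=0$ elsewhere. If $\chi$ restricts to $\psi$ on $\prod_\fp\mathcal O_\fp^\times$, then $\widehat f_\psi(\chi)=\widehat f(\chi_\infty)\sum a_\fn\chi(\fn)$. By Plancherel's theorem, the integral in the lemma is
\begin{equation}\label{planch}
\ll\int_{\mathbb A_K^\times/K^\times}\sum_{\N\fq\le2R}\ \sum_{\psi}\Big|\sum_{\gamma\in K^\times}f_\psi(\gamma x)\Big|^2d^\times x.
\end{equation}

Fix $x$, and put $b_\gamma=f(\gamma x_\infty)a_{(\gamma x)}$. Here $\gamma$ lies in the fractional ideal $\mathfrak a=(x)^{-1}$. The lattice $x_\infty\mathfrak a\subset K_\infty$ has covolume $\asymp|x|$, and all the $b_\gamma$ vanish unless $|x|\gg1/N$. Let $\mathfrak a^*$ be the dual of $\mathfrak a$ for the trace. By Gauss sums and the orthogonality of the characters $\psi$, the integrand of \eqref{planch} is at most
\begin{equation}\label{additive}
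\sum_\xi\Big|\sum_\gamma b_\gamma e^{2\pi i\Tr(\xi\gamma)}\Big|^2,
\end{equation}
where $\xi$ runs over the elements of $K/\mathfrak a^*$ whose annihilator has norm at most $2R$. Any two distinct representatives $\xi,\xi'$ of such elements satisfy
\[
\prod_{v\mid\infty}|(\xi-\xi')/x|_v\gg\frac1{R^2|x|}.
\]

Enclose the support of $f$ in a product of intervals and discs of volume $\mathcal V\asymp T^{-1}+C_2R^2|x|$, where $C_2$ is large. Choose a Schwartz majorant of this set with integral $O(\mathcal V)$ whose additive Fourier transform is supported in the dual product of intervals and discs. The norm is $O(1/\mathcal V)$ on that support. We insert this majorant into the dual form of \eqref{additive} and apply Poisson summation over $x_\infty\mathfrak a$. Only the terms $\xi=\xi'$ remain. By duality, \eqref{additive} is
\[
\ll\frac{\mathcal V}{|x|}\sum_\gamma|b_\gamma|^2\ll\Big(R^2+\frac NT\Big)\sum_\gamma|b_\gamma|^2.
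\]
The integral of $\sum_\gamma|b_\gamma|^2$ over $\mathbb A_K^\times/K^\times$ is $\int f^2\cdot\sum|a_\fn|^2$. Thus \eqref{planch} is $\ll(R^2T+N)\sum|a_\fn|^2$, and $R^2T\le Y^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shifted}]
Put $N=Y^{r/2}\ge Y^2$ and $F(s)=\prod_{e\in E}L(\frac12+e+s,\chi)$. Then
\[
F(0)=\frac1{2\pi i}\int_{(1)}\big(F(s)N^s+F(-s)N^{-s}\big)e^{s^2}\frac{ds}s+O\big((1+\tau)^{O(1)}\big).
\]
The error term occurs only for $\chi=|\cdot|^{it}$. In that case $Y\asymp(1+|t|)^n$, and the factor $e^{s^2}$ controls the residues at the poles of $F$. By \eqref{FE} and Stirling's formula,
\[
F(-s)N^{-s}=h(s,\chi)N^s\prod_{e\in E}L(\half-e+s,\chi^{-1}),
\]
where $h$ is holomorphic and $\ll Y^{O(\nu)}(1+\tau+|s|)^{O(1)}$ for $-\frac14\le\re s\le1$.

Expand both Dirichlet series. For the terms with $\N\fn\le N$, move the line to $\re s=-\frac14$ and collect the residue at $s=0$. Leave the remaining terms on $\re s=1$, and split them into blocks $\N\fn\asymp2^jN$. We apply Lemma~\ref{lem:sieve} to each part. Up to a factor $Y^{O(\nu)}(1+\tau+|s|)^{O(1)}$, the mean square of the initial part is $\ll N\mathfrak S$ and that of the $j$th block is $\ll2^{-j/2}N\mathfrak S$, where
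\[
\mathfrak S=\sum_\fn\frac{|\tau_E(\fn)|^2+|\tau_{E^-}(\fn)|^2}{\N\fn^{1+3\nu}}\ll\sum_\pm\prod_{e,e'\in E}\big|\zeta_K\big(1+3\nu\pm(e+\overline{e'})\big)\big|.
\]
The lemma follows from Minkowski's inequality and the bound $\zeta_K(1+x+it)\prec1+1/(x+|t|)$ for $x>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
Let $r=|E|$. For a box $\cB$ of size $Y$ we have
\begin{equation}\label{onhalf}
\int_\cB|L(\half+it,\chi)|^{2r}d\chi\ll(1+|t|)^{O(1)}Y^{\frac m2+\varepsilon}.
\end{equation}
Unconditionally, this follows from Lemma~\ref{lem:shifted} with $m$ equal shifts. Under GLH, it follows with $m=4$ from the bound for the measure of $\cB$. By Cauchy's formula with a Gaussian kernel, applied between the lines of real parts $\frac12$ and $2$, the same bound holds over $\cB'$ when $\frac12$ is replaced by any real number in $[\frac12+\delta,1]$.

For (a), Lemma~\ref{lem:sieve} and the divisor bound give the estimate $N^{4\delta-2\re s}(Y^2+N)$. On the other hand, the sum equals
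\[
\frac{N^{-s}}{2\pi i}\int_{(2\delta)}\prod_{e\in E}L(\half+e+v,\chi)\,N^v\,\widetilde V_0(v-s)\,dv,
\]
and \eqref{onhalf} gives the estimate $\prec N^{4\delta-2\re s}Y^{m/2+\varepsilon}$. We take the smaller of the two.

For (b), we may assume that $\sigma\le1-\delta$ and $T/2\le|t|\le T$. Put $s=\sigma+it$ and $N=T^{nm/2}$, and let $\tau_r$ denote the coefficients of $\zeta_K^r$. Then
\[
\zeta_K(s)^r=\sum_\fn\frac{\tau_r(\fn)}{\N\fn^s}e^{-\N\fn/N}-\frac1{2\pi i}\int_{(\frac12-\sigma)}\zeta_K(s+v)^r\,\Gamma(v)N^v\,dv+O(1).
\]
By the mean value theorem for Dirichlet polynomials, the square of the sum has integral $\ll T+N^{2-2\sigma+\varepsilon}$. By \eqref{onhalf}, the square of the second term has integral $\ll N^{2-2\sigma+\varepsilon}$. Since $2-2\sigma<2/m$, both are $\ll T^n$ when $\varepsilon$ is small.
\end{proof}

\end{document}
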